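\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}

\title{Compactifiable Stein manifolds without algebraic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

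\begin{abstract}
A Stein surface that is Zariski open in a compact complex surface is known to be quasi-projective. We show that this fails in every higher dimension: there is a Stein threefold which is the complement of a divisor in a compact complex threefold, but is not biholomorphic to any algebraic variety. We also construct a simply connected example of dimension four, and examples where the divisor is smooth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A \emph{compactification} of a complex manifold $U$ is a compact complex manifold $X$ together with a biholomorphism
$$
U \simeq X \setminus D,
$$
where $D \subset X$ is a nowhere dense analytic subset. We say that $U$ is \emph{algebraic} if it is biholomorphic to the analytification of an algebraic variety.

Smooth affine varieties are both Stein and compactifiable, and one would like to know how much of algebraic geometry is forced by these two analytic properties. The compactification itself can be far from the expected one. Serre observed that $(\C^*)^2$ is the complement of a section in a ruled surface over an elliptic curve \cite[Ch.VI, \S 3]{Har70}, \cite[\S 7]{Nee88}, and Stein surfaces can even be compactified by surfaces of class VII, see \cite{How68, Eno81, Tan89}. In all these cases the open surface is nevertheless algebraic. By work of Vo Van Tan this is a general fact:

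\begin{theorem} \cite{Tan84, Tan89} \label{thm:surfaces}
Every compactifiable Stein surface is biholomorphic to a quasi-projective surface.
\end{theorem}

This rests on the classification of compact surfaces, and it leaves open the general form of the compactification problem (see also \cite{Tan91} for threefolds):

\begin{problem} \label{problem}
Is every compactifiable Stein manifold algebraic?
\end{problem}

We know of no earlier counterexample, in any dimension. The closest result is due to Van Why \cite{Van25}, who found a Stein surface that is not biholomorphic to an affine variety and is the complement of a normal crossing divisor in the Kodaira--Thurston manifold. There the divisor and the compactification are symplectic, not holomorphic.

The case of surfaces shows where the difficulty lies. Exhibiting one non-algebraic compactification of $U$ proves nothing, since $U$ may have others that are not bimeromorphic to it. One needs an obstruction that can be read off from $U$ alone.

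\subsection{The main result}

We show that the answer to Problem \ref{problem} is negative from dimension three on. Recall that Fujiki's class $\sC$ contains all compact K\"ahler manifolds and all Moishezon manifolds.

\begin{theorem} \label{thm:main}
There exists a compactifiable Stein threefold $U$ that is not algebraic. More precisely, for every connected complex manifold $W$, including a point, the product $U \times W$ has no compactification of class $\sC$.
\end{theorem}

Taking $W=\C^{n-3}$ and using Theorem \ref{thm:surfaces}, we obtain the answer in all dimensions:

\begin{corollary}
Let $n$ be a positive integer. All compactifiable Stein manifolds of dimension $n$ are algebraic if and only if $n \leq 2$.
\end{corollary}

The proof plays the two algebraic structures of $(\C^*)^2$ against each other. We start with a principal $(\C^*)^2$-bundle over a curve of genus at least two. Using the structure of algebraic torus, we modify finitely many fibres so that the total space becomes Stein. Using Serre's structure, we compactify it. Finally we modify one more fibre along a curve of high genus that is algebraic for Serre's structure. This leaves a trace that no change of compactification can remove: any compactification of class $\sC$ would produce a Hodge structure of weight one and dimension one.

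\subsection{Further counterexamples}

The proof of Theorem \ref{thm:main} uses the first cohomology group, and the divisor at infinity has several components. One might therefore hope for a positive answer when $U$ is simply connected, or when the boundary is smooth. A second obstruction, coming from holomorphic two-forms, rules out both possibilities.

\begin{theorem} \label{thm:simply}
There exists a simply connected compactifiable Stein fourfold that has no compactification of class $\sC$. It is a holomorphic principal $(\C^*)^2$-bundle over a smooth affine surface.
\end{theorem}

\begin{theorem} \label{thm:smooth}
There exist a compact complex manifold $X$ and a smooth connected hypersurface $Y \subset X$ such that $X \setminus Y$ is Stein, with either of the following properties:
\begin{enumerate}
\item $\dim X=6$ and $X \setminus Y$ has no compactification of class $\sC$;
\item $\dim X=10$ and $X \setminus Y$ is not homotopy equivalent to any smooth algebraic variety.
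\end{enumerate}
\end{theorem}

\subsection{Future directions}

Our two main obstructions exclude K\"ahler compactifications together with algebraic ones, so they cannot distinguish between the two. Moreover all our examples have non-trivial topology. We do not know the answer to the following questions.

\begin{problem}
Is a Stein threefold with a K\"ahler compactification algebraic? Is a contractible compactifiable Stein manifold algebraic?
\end{problem}

\section{Preliminaries}

Complex manifolds are connected, but their submanifolds need not be. Cohomology has rational coefficients unless we specify otherwise.

A compact complex space is of class $\sC$ if it is the image of a compact K\"ahler manifold under a holomorphic map. This class is stable under passing to irreducible closed subspaces and under bimeromorphic equivalence \cite{Fuj78}. By the theorems of Nagata, Hironaka and Chow, an algebraic manifold has a compactification of class $\sC$.

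We use the following facts on Stein manifolds \cite[Ch.IV, V]{GR79}. A manifold is Stein if and only if it has no compact analytic subset of positive dimension and, for every sequence without accumulation point, some holomorphic function is unbounded on the sequence. A manifold admitting a finite holomorphic map to a Stein manifold is Stein, and so is the total space of a vector bundle over a Stein manifold.

\begin{lemma} \label{lem:torusbundle}
A holomorphic principal $(\C^*)^2$-bundle over a Stein manifold is Stein.
\end{lemma}

\begin{proof}
If $L_1, L_2$ are the associated line bundles, the total space is a closed submanifold of $L_1 \oplus L_1^{-1} \oplus L_2 \oplus L_2^{-1}$.
\end{proof}

The extension theorem of Kobayashi and Ochiai is what allows us to control an unknown compactification.

\begin{theorem} \cite[Thm.2]{KO75} \label{thm:KO}
Let $X$ be a complex manifold, $D \subset X$ a nowhere dense analytic subset, and $B$ a projective manifold of general type. Every holomorphic submersion $X \setminus D \to B$ extends to a meromorphic map $X \dashrightarrow B$.
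\end{theorem}

We also need Deligne's mixed Hodge theory, as extended to the class $\sC$ by Fujiki.

\begin{theorem} \cite[\S 3.2]{Del71}, \cite[\S 1]{Fuj80} \label{thm:hodge}
Let $V$ be a complex manifold with a given compactification $X$ of class $\sC$.
\begin{enumerate}
\item The groups $H^k(V)$ carry mixed Hodge structures, pure of weight $k$ if $V=X$. They are functorial for holomorphic maps that extend meromorphically to the given compactifications.
\item A non-zero holomorphic $k$-form on $X$ is closed, and its class in $H^k(V,\C)$ is not zero.
\end{enumerate}
\end{theorem}

Finally we fix coordinates for Serre's example.

\begin{notation} \label{not:serre}
Set $T:=(\C^*)^2$ and let $\tau \in \C \setminus \R$. The map
$$
\C^2 \to T, \qquad (\alpha,\beta) \mapsto \big(e^{2\pi i(\alpha-\tau\beta)}, e^{2\pi i \beta}\big)
$$
identifies $T$ with the quotient of $\C^2$ by the group $\Z^2$ generated by $(1,0)$ and $(\tau,1)$. Allowing the value $\beta=\infty$ we obtain a compactification
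$$
T \subset \overline{T} := (\C \times \PP^1)/\Z^2.
$$
The coordinate $\alpha$ defines a $\PP^1$-bundle $\theta: \overline{T} \to E:=\C/(\Z+\tau\Z)$, so $\overline{T}$ is a projective surface. The boundary $\overline{T} \setminus T$ is a section of $\theta$, hence $\theta|_T$ is a homotopy equivalence. The action of $T$ on itself by translations extends to $\overline{T}$.
\end{notation}

\section{General results}

\subsection{Two obstructions}

The hypotheses of the next two statements do not refer to any compactification.

\begin{proposition} \label{prop:parity}
Let $C$ and $\overline{\Gamma}$ be smooth compact curves of genus at least two. Let $f: U \to C$ be a holomorphic submersion, $Z \subset U$ a connected fibre of $f$, and $\rho: Z \to \overline{\Gamma}$ a holomorphic submersion. Assume that the image $I$ of the restriction map
$$
H^1(U) \to H^1(Z)
$$
is contained in $\rho^* H^1(\overline{\Gamma})$ and has odd dimension. Then, for every complex manifold $W$, the product $U \times W$ has no compactification of class $\sC$.
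\end{proposition}

\begin{proof}
Suppose that $X$ is a compactification of $U \times W$ of class $\sC$. By Theorem \ref{thm:KO} the map $U \times W \to C$ extends meromorphically to $X$. Hence the closure of its fibre $Z \times W$ is an irreducible analytic subset of $X$, in which $Z \times W$ is Zariski open. Resolving the singularities of this closure gives a compactification $X'$ of $Z \times W$ of class $\sC$, and the inclusion $Z \times W \subset U \times W$ extends to a holomorphic map $X' \to X$. A second application of Theorem \ref{thm:KO} shows that the map $Z \times W \to \overline{\Gamma}$ induced by $\rho$ extends meromorphically to $X'$.

By Theorem \ref{thm:hodge}(1), the images of $H^1(U \times W)$ and of $H^1(\overline{\Gamma})$ in
$$
H^1(Z \times W) = H^1(Z) \oplus H^1(W)
$$
are therefore mixed Hodge substructures, and the second one is pure of weight one. These images are
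$$
I \oplus H^1(W) \qquad \text{and} \qquad \rho^* H^1(\overline{\Gamma}) \oplus 0.
$$
Their intersection is $I$. Thus $I$ carries a pure Hodge structure of weight one, and its dimension is even, a contradiction.
\end{proof}

\begin{proposition} \label{prop:forms}
Let $B$ be a projective manifold of general type and $\omega \neq 0$ a holomorphic two-form on $B$. Let $f: U \to B$ be a holomorphic submersion such that $f^*[\omega]=0$ in $H^2(U,\C)$. Then $U$ has no compactification of class $\sC$.
\end{proposition}

\begin{proof}
If $X$ is such a compactification, $f$ extends meromorphically to $X$ by Theorem \ref{thm:KO}. The indeterminacy locus has codimension at least two, so $f^*\omega$ extends to a holomorphic two-form on $X$. It is not zero since $f$ is a submersion. This contradicts Theorem \ref{thm:hodge}(2).
\end{proof}

\subsection{Affine modifications}

The following operation is a standard tool in affine geometry \cite{KZ99}. Kaliman \cite{Kal94} combined it with hyperbolicity to distinguish analytic structures.

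\begin{definition} \label{def:modification}
Let $M$ be a complex manifold and $D \subset M$ a smooth hypersurface. Let $S \subset D$ be a closed submanifold of codimension $r \geq 1$ in $D$ that meets every connected component of $D$. The \emph{affine modification of $M$ along $(D,S)$} is the complement $M'$ of the strict transform of $D$ in the blow-up of $M$ along $S$. We denote by $\sigma: M' \to M$ the natural map.
\end{definition}

Choose local coordinates on $M$ such that $D=\{t=0\}$ and $S=\{t=z_1=\ldots=z_r=0\}$. Then $M'$ is the chart of the blow-up given by
$$
z_j = t u_j, \qquad j=1, \ldots, r.
$$
Thus $D':=\sigma^{-1}(D)$ is a smooth hypersurface with equation $t=0$, the map $D' \to S$ is a bundle with fibre $\C^r$, and $\sigma$ identifies $M' \setminus D'$ with $M \setminus D$.

\begin{lemma} \label{lem:modification}
With the notation of Definition \ref{def:modification}:
\begin{enumerate}
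\item if $M$ is Stein, then $M'$ is Stein;
\item the map $\sigma^*: H^1(M) \to H^1(M')$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The non-empty fibres of $\sigma$ are points or affine spaces, so $M'$ has no compact analytic subset of positive dimension. Let $(x_k)$ be a sequence in $M'$ without accumulation point. If $(\sigma(x_k))$ has no accumulation point in $M$, the pull-back of a suitable function on $M$ is unbounded on $(x_k)$. Otherwise we pass to a subsequence such that $\sigma(x_k)$ converges to a point $x$, which must lie in $D$.

Consider $\sI_S \otimes \sO_M(D)$ as a coherent sheaf of meromorphic functions on $M$. Its sections become holomorphic on $M'$. If $x \notin S$, the sheaf is generated near $x$ by $1/t$, which is unbounded on $(x_k)$. If $x \in S$, it is generated near $x$ by $1, u_1, \ldots, u_r$, and one of the $u_j$ is unbounded on $(x_k)$ because the sequence does not accumulate in $M'$. By Cartan's Theorem A, each local generator is a finite linear combination of global sections with coefficients holomorphic near $x$. Hence some global section is unbounded on $(x_k)$.

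(2) By the Gysin sequence
$$
0 \to H^1(M) \to H^1(M \setminus D) \to H^0(D),
$$
the group $H^1(M)$ consists of the classes on $M \setminus D$ that vanish on the boundary of a small disc transverse to $D$, for each component of $D$. The same description holds for $(M',D')$. Since $t$ is an equation of both $D$ and $D'$, a small disc transverse to $D'$ is mapped by $\sigma$ to a disc transverse to $D$. As $S$ meets every component of $D$, the two sets of conditions coincide.
\end{proof}

\section{Threefolds}

\subsection{The construction}

\begin{setup} \label{setup:threefold}
Let $C$ be a smooth compact curve of genus at least two. Choose a finite morphism $\varphi: C \to \PP^1$ that is unramified over the point $o:=[0:1]$, and write $\varphi^{-1}(o)=\{p_1, \ldots, p_d\}$. Set
$$
P := \big\{ (c,v,v') \in C \times (\C^2 \setminus \{0\})^2 \ \big| \ [v]=[v']=\varphi(c) \big\}.
$$
Scaling $v$ and $v'$ makes $P \to C$ a principal $T$-bundle. We denote by $P_c$ its fibre over $c$, and by $s_j \in P_{p_j}$ the point given by $v=v'=(0,1)$.

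Let $U_1 \to P$ be the affine modification along
$$
\big(P_{p_1} \cup \ldots \cup P_{p_d}, \ \{s_1, \ldots, s_d\}\big).
$$
\end{setup}

The manifold $P$ has no non-constant holomorphic function other than those of the ratio $v'/v$, so Lemma \ref{lem:modification}(1) does not apply to it. We argue directly instead.

\begin{lemma} \label{lem:U1}
The threefold $U_1$ is Stein.
\end{lemma}

\begin{proof}
Consider the map
$$
\mu: \C^2 \to \C^2 \setminus \{0\}, \qquad (a,b) \mapsto (a,1+ab),
$$
and the closed analytic subset
$$
Q := \big\{ (c,a,b,a',b') \in C \times \C^4 \ \big| \ [\mu(a,b)]=[\mu(a',b')]=\varphi(c) \big\}.
$$
The projection $Q \to \C^4$ is finite, since $\varphi$ is. It is thus enough to show that the map $Q \to P$ given by $v=\mu(a,b)$, $v'=\mu(a',b')$ is the modification $U_1 \to P$.

The map $\mu$ is an isomorphism over the set where the first coordinate is not zero. So $Q \to P$ is an isomorphism over $C \setminus \varphi^{-1}(o)$. Near $p_j$ we have $\varphi=[t:1]$ for a local coordinate $t$ on $C$, and we trivialise $P$ by writing
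$$
v = x \cdot (t,1), \qquad v' = y \cdot (t,1), \qquad (x,y) \in T.
$$
The point $s_j$ is given by $t=0$, $x=y=1$. The equation $\mu(a,b)=v$ means that $a=xt$ and $1-x^{-1}=tb$, and similarly for $v'$. Hence, over a neighbourhood of $p_j$, the space $Q$ is the subset of $P \times \C^2$ defined by
$$
1-x^{-1} = tb, \qquad 1-y^{-1} = tb'.
$$
These are the equations of the affine modification along $(P_{p_j}, s_j)$.
\end{proof}

The threefold $U_1$ is still algebraic, in fact affine. We destroy this property with one more modification.

\begin{setup} \label{setup:U}
In Setup \ref{setup:threefold}, fix a point $q \in C \setminus \varphi^{-1}(o)$, and identify $P_q$ with $T$ by choosing a base point. Fix any $\tau \in \C \setminus \R$, and let $T \subset \overline{T}$ be as in Notation \ref{not:serre}. Let
$$
\overline{\Gamma} \subset \overline{T}
$$
be a smooth connected curve of genus at least two, for instance a general member of a high multiple of an ample linear system. In view of its genus, $\overline{\Gamma}$ is neither the boundary section nor a fibre of $\theta$. So $\Gamma := \overline{\Gamma} \cap T$ is the complement of finitely many points in $\overline{\Gamma}$, and $\theta$ maps $\overline{\Gamma}$ onto $E$.

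Let $U \to U_1$ be the affine modification along $(P_q,\Gamma)$. We denote by $\sigma: U \to P$ and $f: U \to C$ the natural maps, and set $Z:=f^{-1}(q)$.
\end{setup}

By the local description of affine modifications, $f$ is a submersion. Its fibres over the points $p_j$ are isomorphic to $\C^2$, the fibre $Z$ is a $\C$-bundle over $\Gamma$, and all other fibres are isomorphic to $T$.

\begin{lemma} \label{lem:U}
The threefold $U$ is Stein and compactifiable.
\end{lemma}

\begin{proof}
It is Stein by Lemma \ref{lem:U1} and Lemma \ref{lem:modification}(1).

Since $T$ acts on $\overline{T}$, we can form the associated bundle
$$
\overline{P} := (P \times \overline{T})/T \to C.
$$
This is a compact threefold containing $P$ as the complement of a smooth divisor $\Sigma$. The points $s_j$ and the curve $\overline{\Gamma} \subset \overline{P}_q$ are disjoint compact submanifolds of $\overline{P}$. Let $X \to \overline{P}$ be their blow-up. Then $U$ is obtained from $X$ by removing the preimage of $\Sigma$ and the strict transforms of the fibres $\overline{P}_{p_1}, \ldots, \overline{P}_{p_d}, \overline{P}_q$.
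\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\rho: Z \to \Gamma \subset \overline{\Gamma}$ be the restriction of $\sigma$. It is a submersion, and $Z$ is connected.

\begin{lemma} \label{lem:line}
The image of $H^1(U) \to H^1(Z)$ is a one-dimensional subspace of $\rho^* H^1(\overline{\Gamma})$.
\end{lemma}

\begin{proof}
Let $L^\times$ be the complement of the zero section in $L:=\varphi^* \sO_{\PP^1}(-1)$. The map $(v,v') \mapsto (v,v'/v)$ is an isomorphism
$$
P \simeq L^\times \times \C^*.
$$
Since $\deg L=-d \neq 0$, the Gysin sequence shows that $H^1(C) \to H^1(L^\times)$ is an isomorphism. Classes coming from $C$ vanish on $P_q$. So the image of $H^1(P) \to H^1(P_q)=H^1(T)$ is the line spanned by the class $\eta \neq 0$ that comes from the factor $\C^*$.

By Lemma \ref{lem:modification}(2), applied twice, $\sigma^*: H^1(P) \to H^1(U)$ is an isomorphism. Hence the image of $H^1(U) \to H^1(Z)$ is spanned by the pull-back of $\eta$ under $Z \to \Gamma \subset T$.

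As $\theta|_T$ is a homotopy equivalence, we have $\eta=(\theta|_T)^* e$ for some non-zero $e \in H^1(E)$. The pull-back of $\eta$ to $Z$ is therefore
$$
\rho^* (\theta|_{\overline{\Gamma}})^* e \in \rho^* H^1(\overline{\Gamma}).
$$
This class is not zero, because each of the maps
$$
H^1(E) \to H^1(\overline{\Gamma}) \to H^1(\Gamma) \to H^1(Z)
$$
is injective: $\overline{\Gamma} \to E$ is finite and surjective, $\overline{\Gamma} \setminus \Gamma$ is finite, and $Z \to \Gamma$ is a $\C$-bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The threefold $U$ of Setup \ref{setup:U} is Stein and compactifiable by Lemma \ref{lem:U}. By Lemma \ref{lem:line} it satisfies the assumptions of Proposition \ref{prop:parity}. Hence $U \times W$ has no compactification of class $\sC$, and in particular it is not algebraic.
\end{proof}

\begin{remarks}
1) The construction of Lemma \ref{lem:U} also compactifies the affine threefold $U_1$, by a manifold bimeromorphic to $X$. So the bimeromorphic type of one compactification does not decide whether a Stein manifold is algebraic.

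2) A holomorphic map from $U$ to a curve of genus at least two is constant on every fibre of $f$ isomorphic to $T$. As $f$ is a surjective submersion with connected fibres, the map factors through $f$. Thus $U$ determines $C$, and we obtain uncountably many examples that are pairwise not biholomorphic.
\end{remarks}

\section{A simply connected example}

The Chern classes of a principal elliptic bundle over a projective manifold need not be of type $(1,1)$, cf.\ \cite{Bla56, Hof93}. We combine this with Serre's example in order to compactify $T$-bundles with transcendental Chern classes.

\begin{proposition} \label{prop:compactify}
Let $B$ be a projective manifold and $H$ an effective divisor on $B$ with $H^2(B,\sO_B(H))=0$. Let $\gamma_1,\gamma_2 \in H^2(B,\Z)$ and $\tau \in \C \setminus \R$ be such that $\gamma_1+\tau\gamma_2$ has image zero in $H^2(B,\sO_B)$.

Then there is a holomorphic principal $T$-bundle over $B_0:=B \setminus \operatorname{Supp} H$ whose Chern classes are the restrictions of $\gamma_1$ and $\gamma_2$, and whose total space is compactifiable.
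\end{proposition}

\begin{proof}
Choose a finite Stein cover $(B_j)$ of $B$ such that $H$ has an equation $h_j$ on $B_j$, and such that $\gamma_1$, $\gamma_2$ are represented by integral \v{C}ech cocycles $m$, $n$. By assumption there are alternating $1$-cochains $(a_{jk})$ with values in $\sO_B$ and $(b_{jk})$ with values in $\sO_B(H)$ such that
$$
\delta a = m+\tau n, \qquad \delta b = n.
$$
Here $b_{jk}$ is a meromorphic function such that $h_j b_{jk}$ is holomorphic. Since $\delta(a-\tau b)=m$, the functions
$$
\big(e^{2\pi i(a_{jk}-\tau b_{jk})}, \ e^{2\pi i b_{jk}}\big)
$$
form a $T$-valued cocycle over $B_0$ with the required Chern classes. Let $U \to B_0$ be the corresponding bundle. In the coordinates of Notation \ref{not:serre}, its transition maps are
$$
\alpha_j = \alpha_k + a_{jk}, \qquad \beta_j = \beta_k + b_{jk}.
$$
We remove the poles by passing to the coordinate $w_j := h_j \beta_j$. More precisely, set
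$$
X_j := (B_j \times \C \times \PP^1)/\Z^2,
$$
where the two generators send $(\alpha_j,w_j)$ to $(\alpha_j+1,w_j)$ and to $(\alpha_j+\tau,w_j+h_j)$. This is a $\PP^1$-bundle over $B_j \times E$, so it is smooth and proper over $B_j$. The transition maps become
$$
\alpha_j = \alpha_k + a_{jk}, \qquad w_j = \frac{h_j}{h_k} \, w_k + h_j b_{jk}.
$$
They commute with the actions of $\Z^2$ and define isomorphisms between $X_k$ and $X_j$ over all of $B_j \cap B_k$. The cocycle condition holds over $B_0$, hence everywhere. So the $X_j$ glue to a compact manifold $X \to B$. The bundle $U$ is the complement in $X$ of the divisor $\{w_j=\infty\}$ and of the preimage of $\operatorname{Supp} H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simply}]
Let
$$
B := \{ z_0^8+z_1^8+z_2^8+z_3^8=0 \} \subset \PP^3.
$$
This is a simply connected surface with $K_B \simeq \sO_B(4)$, so it is of general type. The curve $H_0:=B \cap \{z_0=0\}$ is smooth and connected, and $H:=5H_0$ satisfies $H^2(B,\sO_B(H))=0$. The affine surface $B_0=B \setminus H_0$ is the Milnor fibre of an isolated singularity in $\C^3$, so it is simply connected \cite[\S 6, \S 9]{Mil68}.

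Squaring the coordinates gives a finite morphism from $B$ onto the Fermat quartic. Let $\omega \neq 0$ be the pull-back of a holomorphic two-form on this K3 surface. The quartic has Picard number $20$, see for instance \cite{SSL10}, so its transcendental lattice has rank two. Hence the real and imaginary parts of $[\omega]$ span a plane in $H^2(B,\R)$ that is defined over $\Q$. Let $\gamma_1,\gamma_2$ be a basis of the intersection of this plane with $H^2(B,\Z)$. After scaling $\omega$ we have
$$
[\omega] = \gamma_1+\tau\gamma_2, \qquad \tau \in \C \setminus \R.
$$
This class is of type $(2,0)$, so its image in $H^2(B,\sO_B)$ vanishes.

Let $f: U \to B_0$ be the compactifiable $T$-bundle given by Proposition \ref{prop:compactify}. It is a Stein fourfold by Lemma \ref{lem:torusbundle}. The Chern classes of a principal bundle vanish on its total space, so $f^*[\omega]=0$. By Proposition \ref{prop:forms}, $U$ has no compactification of class $\sC$.

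By the homotopy sequence of $f$ and the Hurewicz theorem, $\pi_1(U)$ is the cokernel of
$$
(\gamma_1,\gamma_2): H_2(B_0,\Z) \to \Z^2.
$$
We show that this map is surjective. The classes $\gamma_1,\gamma_2$ span a primitive sublattice of $H^2(B,\Z)$, so every element of $\Z^2$ is their value on some class $z \in H_2(B,\Z)$. The surface $B$ contains a line $\ell$. Since $\int_\ell \omega=0$, both $\gamma_1$ and $\gamma_2$ vanish on $\ell$. Replacing $z$ by $z-(z \cdot H_0)\ell$, we may thus assume that $z \cdot H_0=0$. In the exact sequence
$$
H_2(B_0,\Z) \to H_2(B,\Z) \to H_2(B,B_0;\Z) \simeq \Z
$$
the second map is the intersection with $H_0$. So $z$ comes from $B_0$, and $U$ is simply connected.
\end{proof}

\section{Smooth boundaries}

An affine bundle over a compact manifold is the complement of a smooth hypersurface in its projective completion. So for Theorem \ref{thm:smooth} we look for affine bundles with Stein total space. Complex tori carry such bundles, with total space $(\C^*)^{2n}$ \cite[Prop.2.13]{GW20}. We use the analogous construction for nilmanifolds.

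\subsection{Affine bundles over nilmanifolds}

\begin{setup} \label{setup:nil}
For $k \geq 0$ let $N$ be the endomorphism of $\C^k$ with $Ne_j=6e_{j+1}$ for $j<k$ and $Ne_k=0$. Let $G_k$ be the nilpotent complex Lie group $\C \times \C^k$ with the law
$$
(t,v) \cdot (s,w) = (t+s, \ v+e^{tN}w),
$$
and let $\fg_k$ be its Lie algebra. Left translations are affine transformations of $\C^{k+1}$, and complex conjugation of the coordinates is a group automorphism.

Suppose that $k \leq 4$. Then $e^{tN}$ has entries in $\Z[t]$, so the points with coordinates in $\Z[i]$ form a discrete subgroup $\Lambda_k \subset G_k$. We set
$$
M_k := \Lambda_k \backslash G_k, \qquad V_k := \Lambda_k \backslash (G_k \times G_k),
$$
where $\lambda \in \Lambda_k$ acts on the product by $(g,g') \mapsto (\lambda g, \overline{\lambda} g')$. The first projection makes $V_k \to M_k$ a holomorphic affine bundle with fibre $\C^{k+1}$.
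\end{setup}

The Stein property in the next statement is a special case of results of Gilligan and Huckleberry \cite{GH78}. We include the short proof.

\begin{lemma} \label{lem:nil}
For $k \leq 4$ the manifold $M_k$ is compact and the manifold $V_k$ is Stein.
\end{lemma}

\begin{proof}
The vectors $(1,1)$ and $(i,-i)$ form a basis of $\C^2$, so
$$
V_0 = \C^2/\{(\lambda,\overline{\lambda}) \mid \lambda \in \Z[i]\} \simeq T.
$$
Forgetting the last coordinate is a homomorphism $G_k \to G_{k-1}$ with central kernel $\C$. It maps $\Lambda_k$ onto $\Lambda_{k-1}$ with kernel $\Z[i]$. Hence $M_k \to M_{k-1}$ is a principal bundle under the elliptic curve $M_0=\C/\Z[i]$, and $V_k \to V_{k-1}$ is a principal bundle under $V_0 \simeq T$. We conclude by induction and Lemma \ref{lem:torusbundle}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}

For the second part we need Morgan's restriction on fundamental groups. We write $\fg=\fg^{(1)} \supset \fg^{(2)} \supset \ldots$ for the lower central series of a Lie algebra.

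\begin{theorem} \cite[\S 9, \S 10]{Mor78} \label{thm:morgan}
Let $V$ be a smooth algebraic variety. There exist a free complex Lie algebra $F$ on finitely many generators of weights $1$ and $2$, and an ideal $R \subset F$ generated by homogeneous elements of weight at most $4$, such that the lower central quotients of $F/R$ are the complex Malcev Lie algebras of the lower central quotients of $\pi_1(V)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
(1) The manifold $M_1$ is the abelian surface $(\C/\Z[i])^2$, with coordinates $(s,w_1)$. The one-form $dw_2-6s\,dw_1$ on $G_2$ is left invariant, so it descends to $M_2$. Its differential is $-6\,ds \wedge dw_1$. Thus the two-form $ds \wedge dw_1$ on $M_1$ becomes exact on $M_2$.

Let $B \to M_1$ be a double cover branched along a smooth ample curve. Then $B$ is a surface of general type, and the pull-back $\omega$ of $ds \wedge dw_1$ to $B$ is not zero. Set
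$$
U := V_2 \times_{M_1} B.
$$
This is an affine bundle of rank three over the compact threefold $M_2 \times_{M_1} B$. Hence $U=X \setminus Y$, where $X$ is the projective completion and $Y$ is the bundle of hyperplanes at infinity. The sixfold $U$ is finite over $V_2$, so it is Stein by Lemma \ref{lem:nil}. The map $U \to B$ is a submersion, and the pull-back of $\omega$ to $U$ is exact. By Proposition \ref{prop:forms}, $U$ has no compactification of class $\sC$.

(2) Let $X$ be the projective completion of $V_4 \to M_4$ and $Y:=X \setminus V_4$. Then $\dim X=10$, the hypersurface $Y$ is smooth and connected, and $V_4$ is Stein with fundamental group $\Lambda_4$. Since $\Lambda_4$ is a cocompact lattice in the real Lie group underlying $G_4$, its complex Malcev Lie algebra is
$$
\fg := \fg_4 \otimes_\R \C \simeq \fg_4 \oplus \fg_4.
$$
We have $\fg^{(5)}=0$. On the other hand $\tilde{\fg} := \fg_5 \oplus \fg_4$ is a central extension of $\fg$ with $\tilde{\fg}^{(5)} \neq 0$.

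Suppose that $\Lambda_4$ is the fundamental group of a smooth algebraic variety, and let $F$, $R$ be as in Theorem \ref{thm:morgan}. The lower central series of $F/R$ is constant from the fifth term on. As $F/R$ is graded by positive weights, this term is zero. Hence $F/R \simeq \fg$ and $F^{(5)} \subset R$. The graded vector space $R/[F,R]$ is concentrated in weights at most $4$, while $F^{(5)}$ is spanned by homogeneous elements of weight at least $5$. Therefore
$$
F^{(5)} \subset [F,R].
$$
Lift $F \to \fg$ to a homomorphism $\psi: F \to \tilde{\fg}$. Then $\psi(R)$ is central, so $\psi$ vanishes on $[F,R]$ and hence on $F^{(5)}$. But $\tilde{\fg}$ is spanned by $\psi(F)$ and its centre, so $\psi(F^{(5)})=\tilde{\fg}^{(5)} \neq 0$, a contradiction.
\end{proof}

\end{document}
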